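\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\mysec}[1]{\stepcounter{section}%
\section*{\normalsize\normalfont\scshape\centering \thesection. #1}}
\newcommand{\note}{\par\medskip\noindent{\em Note.} }

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{obs}[theo]{Observation}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\begin{center}
{\Large\bf Fremlin's problem DU and the $\ell^1$--theorem\\[3pt]
for uncountable families}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{quotation}
\small\noindent
{\sc Abstract.}
We solve the problem of Argyros and Fremlin known as DU: in ZFC there is
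a compact hereditary family of finite subsets of $\omega_1$ which
contains, for every finite set, a subset of relative size at least
$1-\eps$. Hence a reflexive space can contain $\aleph_1$ unit vectors all
of whose signed averages have norm at least $1-\eps$.

The cardinal $\aleph_1$ is optimal. Under Chang's conjecture, every
bounded family of $\aleph_2$ vectors with large signed averages contains
an $\ell^1$--sequence, with no loss in the constant.
\end{quotation}
\bigskip

\mysec{Introduction}

Two theorems will be proved. In both of them the scalar field $\K$ may be
real or complex.

\begin{quote}
{\bf Theorem A (a Schreier family on $\omega_1$):} Let $0<\eps<1$. There
is a family $\F$ of finite subsets of $\omega_1$, closed under taking
subsets, such that every finite $A\subset\omega_1$ contains a $B\in\F$
with $|B|\ge(1-\eps)|A|$, whereas no infinite set has all its finite
subsets in $\F$.

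Consequently there is a reflexive Banach space with a normalized
$1$--unconditional basis $(e_\alpha)_{\alpha<\omega_1}$ such that
$\|\sum_{\alpha\in A}\theta_\alpha e_\alpha\|\ge(1-\eps)|A|$ whenever $A$
is finite and $|\theta_\alpha|=1$.

{\bf Theorem B (an $\ell^1$--theorem on $\omega_2$):} Assume Chang's
conjecture. Let $(x_\alpha)_{\alpha<\omega_2}$ be a family in a Banach
space such that $\|\sum_{\alpha\in A}\theta_\alpha x_\alpha\|\ge c|A|$
whenever $A$ is finite and $|\theta_\alpha|=1$. Then there are distinct
$\alpha_1,\alpha_2,\ldots$ with
$\|\sum a_ix_{\alpha_i}\|\ge c\sum|a_i|$ for all finite sequences of
scalars.
\end{quote}

By Rosenthal's theorem [12], a bounded sequence has a weak Cauchy
subsequence unless it has an $\ell^1$--subsequence, that is, one
equivalent to the unit vector basis of $\ell^1$. Behrends [3] gave a
quantitative form of this in terms of $\eps$--$\ell^1$--blocks, which are
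combinations $\sum a_\rho x_{i_\rho}$ with $\sum|a_\rho|=1$ and norm at
most $\eps$. He also examined what happens when only blocks of bounded
length are allowed. We consider the restriction that all $|a_\rho|$ be
equal. Can $\ell^1$ be detected by such signed averages alone?

For sequences it cannot, as is shown by Schreier's family
$\{B\subset\N: |B|\le\min B\}$ ([13]). For uncountable families the
question is equivalent to a Ramsey problem (see section 4). A family $\F$
of finite subsets of a set $\Gamma$ is called {\em hereditary} if it is
closed under taking subsets. A hereditary family is {\em compact} if no
infinite set has all its finite subsets in $\F$; this means that $\F$ is
closed in $\{0,1\}^\Gamma$. It is {\em $\delta$--filling}, where
$\delta>0$, if every finite $A\subset\Gamma$ contains a $B\in\F$ with
$|B|\ge\delta|A|$. Schreier's family is compact and $1/2$--filling.
Problem DU of Fremlin's list [8], which goes back to Argyros, asks whether
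such a family can exist on $\omega_1$, or on the continuum. See also [1],
[2], [5] and [6].

To our knowledge no example on an uncountable set was known, even under
additional axioms. The closest results are the following. Compact families
on the continuum exist if $\delta|A|$ is weakened to a prescribed function
of order $o(|A|)$ ([8]). Under the continuum hypothesis there are
$1/2$--filling families on $\omega_1$ for which no {\em uncountable} set
has all its finite subsets in the family (see [6]). Compact families with
weaker largeness properties were constructed by Avil\'es, Plebanek and
Rodr\'{\i}guez [2] and by L\'opez-Abad and Todorcevic [10]. In the
opposite direction, Dodos and Kanellopoulos [5] proved that an analytic
filling family on the Cantor set is never compact, and there is no compact
filling family on a Ramsey cardinal ([1]) or on a real-valued measurable
cardinal ([8]).

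Theorem A settles the problem for $\omega_1$. Theorem B brings
non-existence down from large cardinals to $\aleph_2$. It follows, granted
the consistency of Chang's conjecture, that ZFC provides compact filling
families on $\omega_1$ but not on $\omega_2$, and that the problem for the
continuum is undecidable.

{\it Section 2} contains two combinatorial lemmas, the first of which is
due to Todorcevic. The family on $\omega_1$ is constructed in
{\it section 3}, and {\it section 4} passes from families of sets to
Banach spaces. In {\it section 5} we derive a Ramsey theorem from Chang's
conjecture. It is used in {\it section 6} to turn arbitrary blocks into
averages, which proves theorem B. Throughout, $\N=\{1,2,\ldots\}$.

\mysec{A Schreier family on $\omega_1$: preparations}

We first exhaust the countable ordinals by finite sets in a coherent way.
The lemma is a form of Todorcevic's theorem on the existence of a
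subadditive function $\rho$ on $\omega_1$ ([14]). A direct proof is
included for completeness.

\begin{lemma}
There are sets $N_k(\beta)\subset[0,\beta]$, for $k\in\N$ and
$\beta<\omega_1$, such that
\begin{enumerate}
\item[\rm(a)] $\beta\in N_k(\beta)$ and $|N_k(\beta)|\le k$;
\item[\rm(b)] $N_1(\beta)\subset N_2(\beta)\subset\ldots$ and
$\bigcup_kN_k(\beta)=[0,\beta]$;
\item[\rm(c)] if $\alpha\in N_k(\beta)$, then
$N_k(\alpha)=N_k(\beta)\cap[0,\alpha]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use recursion on $\beta$ and require in addition that
\begin{enumerate}
\item[(d)] $k-|N_k(\beta)|\to\infty$ as $k\to\infty$.
\end{enumerate}
Put $N_k(0)=\{0\}$. For $\beta>0$ choose ordinals
$\beta_1\le\beta_2\le\ldots$ below $\beta$ such that every $\alpha<\beta$
satisfies $\alpha\le\beta_j$ for some $j$. (If $\beta$ is a successor, a
constant sequence will do.) By (b) and (d) for the $\beta_j$ there are
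$k_1<k_2<\ldots$ such that, for all $k\ge k_j$,
$$
|N_k(\beta_j)|\le k-j\qquad\mbox{and}\qquad
\beta_1,\ldots,\beta_j\in N_k(\beta_j).
$$
Property (c) for $\beta_j$ then gives
\begin{equation}
N_k(\beta_i)\subset N_k(\beta_j)\qquad(i\le j,\ k\ge k_j).
\end{equation}
Define
$$
N_k(\beta)=
\begin{cases}
\{\beta\}&\mbox{if } k<k_1,\\
N_k(\beta_j)\cup\{\beta\}&\mbox{if } k_j\le k<k_{j+1}.
\end{cases}
$$
In the second case $|N_k(\beta)|\le k-j+1$, so (a) and (d) hold. Property
(c) is inherited from the $\beta_j$. By (1) and (b) for the $\beta_j$, the
sets $N_k(\beta)$ increase with $k$, and $N_k(\beta)$ contains
$N_k(\beta_i)$ as soon as $k\ge k_i$. This proves (b).
\end{proof}

The second lemma is a counting argument on a finite set.

\begin{defi}
Let $S$ be a finite linearly ordered set. A collection $\mathcal C$ of
nonempty subsets of $S$ is {\em laminar} if any two of its members are
disjoint or comparable by inclusion. For $L\in\N$, a point $x\in S$ is an
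{\em $L$--leader} of $\mathcal C$ if there are $D\subset E$ in
$\mathcal C$ with
$$
\min D=\min E=x,\qquad |D|\ge L,\qquad |E\setminus D|\ge L.
$$
\end{defi}

\begin{lemma}
A laminar collection on $S$ has at most $|S|/L$ $L$--leaders.
\end{lemma}

\begin{proof}
For every $L$--leader $x$ fix sets $D_x\subset E_x$ as in 2.2. Different
leaders have different sets $E_x$, because $x=\min E_x$. For $T\subset S$
let $\nu(T)$ be the number of $L$--leaders $x$ with $E_x\subset T$. We
show by induction on $|T|$ that
\begin{equation}
\nu(T)\le |T|/L-1\qquad\mbox{whenever }|T|\ge L .
\end{equation}
This suffices, since there are no $L$--leaders if $|S|<L$.

We may assume that $\nu(T)>0$. Let $E_x$ be maximal among the sets $E_y$
which are contained in $T$. Suppose that $y\ne x$ and $E_y\subset E_x$.
Then $x\notin E_y$, for otherwise $x$ would be the minimum of $E_y$. So
$E_y$ does not contain $D_x$, and by laminarity it lies in $D_x$ or in
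$E_x\setminus D_x$. Each of these two sets has at least $L$ and fewer than
$|T|$ elements. Therefore
$$
\nu(E_x)\le1+\Bigl(\frac{|D_x|}{L}-1\Bigr)
+\Bigl(\frac{|E_x\setminus D_x|}{L}-1\Bigr)=\frac{|E_x|}{L}-1 .
$$
The maximal sets $E_x$ are pairwise disjoint, and every $E_y\subset T$
lies in one of them. Summing over them we obtain (2).
\end{proof}

\mysec{A Schreier family on $\omega_1$}

\begin{theo}
For every $0<\eps<1$ there is a compact $(1-\eps)$--filling family on
$\omega_1$.
\end{theo}

Fix sets $N_k(\beta)$ as in 2.1 and an integer $M\ge2/\eps$. Put
$h(n)=Mn2^n$, so that
\begin{equation}
\sum_{n=1}^\infty\frac{n}{h(n)}=\frac1M .
\end{equation}
Every finite $A\subset\omega_1$ will be thinned out twice,
$A\supset A'\supset A''$, and the family will consist of the subsets of
the sets $A''$. The first step makes it possible to pass to limits as $A$
varies. The second step ensures that an infinite limit would produce an
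infinite decreasing sequence of ordinals.

\begin{defi}
Let $A\subset\omega_1$ be finite. A point $\alpha\in A$ is {\em crowded}
in $A$ if
$$
|\{\beta\in A:\alpha\in N_k(\beta)\}|>h(k)\qquad\mbox{for some }k .
$$
Let $A'$ be the set of those points of $A$ which are not crowded in $A$.
For $\alpha\in A'$ and $k\in\N$ put
$$
m_k(\alpha)=\min\bigl(N_k(\alpha)\cap A'\bigr),\qquad
C_k^A(\alpha)=\{\beta\in A': m_k(\beta)=m_k(\alpha)\}.
$$
The sets $C_k^A(\alpha)$ are the {\em clusters} of $A$.
\end{defi}

\begin{obs}
Let $\alpha,\beta\in A'$ and $k\in\N$.
\begin{enumerate}
\item[\rm(i)] If $\alpha\in N_k(\beta)$, then
$C^A_k(\alpha)=C^A_k(\beta)$.
\item[\rm(ii)] $\min C^A_k(\alpha)\in N_k(\alpha)$ and
$|C^A_k(\alpha)|\le h(k)$.
\item[\rm(iii)] $C^A_k(\alpha)\subset C^A_{k+1}(\alpha)$, and the clusters
form a laminar collection on $A'$.
\end{enumerate}
\end{obs}

\begin{proof}
(i) By 2.1(c), $N_k(\alpha)\cap A'$ is a nonempty initial segment of
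$N_k(\beta)\cap A'$. Thus the two sets have the same minimum.

(ii) Let $\mu=m_k(\alpha)$. Then $\mu\in N_k(\alpha)\cap A'$, and
$\mu\in C^A_k(\alpha)$ by (i). Every $\gamma\in C^A_k(\alpha)$ satisfies
$\mu\in N_k(\gamma)$. Hence $\mu$ is the minimum of the cluster, and since
$\mu$ is not crowded there are at most $h(k)$ such $\gamma$.

(iii) With $\mu$ and $\gamma$ as before, $\mu$ belongs to both
$N_{k+1}(\gamma)$ and $N_{k+1}(\alpha)$. By (i) it follows that
$C^A_{k+1}(\gamma)=C^A_{k+1}(\mu)=C^A_{k+1}(\alpha)$. So for each $k$ the
sets $C_k^A(\cdot)$ partition $A'$, and these partitions become coarser as
$k$ increases.
\end{proof}

Next we remove the points whose cluster grows substantially, twice in
succession, without acquiring a new minimum.

\begin{defi}
A point $\alpha\in A'$ is {\em early} in $A$ if there are clusters
$C\subset D\subset E$ of $A$ such that $\alpha\in C$ and
$$
\min C=\min D=\min E,\qquad |D|\ge h(|C|),\qquad
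|E\setminus D|\ge h(|C|).
$$
Let $A''$ be the set of those points of $A'$ which are not early in $A$.
\end{defi}

\begin{lemma}
$|A''|\ge(1-\eps)|A|$ for every finite $A\subset\omega_1$.
\end{lemma}

\begin{proof}
Fix $k$. By 2.1(a) there are at most $k|A|$ pairs
$(\alpha,\beta)\in A\times A$ with $\alpha\in N_k(\beta)$. So at most
$k|A|/h(k)$ points are crowded on account of this $k$, and (3) yields
$|A\setminus A'|\le|A|/M$.

Now fix $n$ and consider the triples $C\subset D\subset E$ of 3.4 with
$|C|=n$. The common minimum of such a triple is an $h(n)$--leader of the
collection of clusters. By 2.3 there are at most $|A|/h(n)$ possibilities
for it. The clusters containing a given point form a chain, so $C$ is
determined by its minimum and by $n$. Hence these sets $C$ together cover
at most $n|A|/h(n)$ points, and (3) yields $|A'\setminus A''|\le|A|/M$.
Since $2/M\le\eps$, the lemma follows.
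\end{proof}

\begin{proof}[Proof of theorem 3.1]
Let
$$
\F=\{B: B\subset A''\mbox{ for some finite }A\subset\omega_1\}.
$$
This family is hereditary, and it is $(1-\eps)$--filling by 3.5. Suppose
that it is not compact. Then there are $\alpha_1<\alpha_2<\ldots$ in
$\omega_1$ and finite sets $A_1,A_2,\ldots$ with
$$
\{\alpha_1,\ldots,\alpha_j\}\subset A_j''\qquad(j\in\N).
$$
Write $\alpha=\alpha_1$ and $C_{j,k}=C_k^{A_j}(\alpha)$. By 3.3(ii) the
pair $(\min C_{j,k},|C_{j,k}|)$ lies in the finite set
$N_k(\alpha)\times\{1,\ldots,h(k)\}$, which does not depend on $j$. A
diagonal argument provides an infinite $J\subset\N$, ordinals $\lambda_k$
and integers $s_k$ such that, for each $k$,
\begin{equation}
\min C_{j,k}=\lambda_k\quad\mbox{and}\quad|C_{j,k}|=s_k
\qquad\mbox{for all sufficiently large }j\in J .
\end{equation}

By 3.3(iii) we have $\lambda_1\ge\lambda_2\ge\ldots$\,. Since the
$\lambda_k$ are ordinals, there is a $k_0$ such that
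$\lambda_k=\lambda_{k_0}$ for all $k\ge k_0$.

On the other hand $s_k\to\infty$. Indeed, let $r$ be given. By 2.1(b),
for all large $k$ we have $\alpha\in N_k(\alpha_i)$ for $i=1,\ldots,r$. If
$j\ge r$, the points $\alpha_1,\ldots,\alpha_r$ lie in $A_j'$, and so they
lie in $C_{j,k}$ by 3.3(i). Thus $s_k\ge r$ for these $k$.

We can therefore choose $k_2>k_1>k_0$ with
$$
s_{k_1}\ge h(s_{k_0}),\qquad s_{k_2}-s_{k_1}\ge h(s_{k_0}).
$$
Take $j\in J$ so large that (4) holds for $k_0$, $k_1$ and $k_2$. The
clusters $C_{j,k_0}\subset C_{j,k_1}\subset C_{j,k_2}$ then show that
$\alpha$ is early in $A_j$. This contradicts $\alpha\in A_j''$.
\end{proof}

\note The proportion $1-\eps$ cannot be replaced by one which tends to $1$
as $|A|\to\infty$. If $\F$ is compact and hereditary on $\omega_1$, there
are uncountably many pairwise disjoint finite sets outside $\F$, and
infinitely many of them have the same size $r$. If $A$ is a finite union
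of these, every $B\subset A$ in $\F$ satisfies $|B|\le(1-1/r)|A|$.

\mysec{Blocks with coefficients of constant modulus}

\begin{defi}
Let $c>0$. A family $(x_\gamma)_{\gamma\in\Gamma}$ in a Banach space has
{\em $c$--large averages} if
$\|\sum_{\gamma\in A}\theta_\gamma x_\gamma\|\ge c|A|$ for all finite
$A\subset\Gamma$ and all scalars $\theta_\gamma$ of modulus one.
\end{defi}

The passage from sets to vectors is by standard methods. We use the
following theorem of Davis, Figiel, Johnson and Pe{\l}czy\'nski [4]. Let
$W$ be a weakly compact absolutely convex set in a Banach space $Y$, and
let $\|\cdot\|_n$ be the gauge of $2^nW+2^{-n}B_Y$. Then the $y\in Y$ for
which $|y|=(\sum_{n\ge1}\|y\|_n^2)^{1/2}$ is finite form a reflexive
Banach space $Y_0$. The inclusion of $Y_0$ in $Y$ is continuous, and the
unit ball of $Y_0$ contains $W$.

\begin{theo}
If there is a compact $\delta$--filling family $\F$ on $\Gamma$, then
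there is a reflexive Banach space with a normalized $1$--unconditional
basis $(e_\gamma)_{\gamma\in\Gamma}$ which has $\delta$--large averages.
\end{theo}

\begin{proof}
Let $K$ be the set of all $t\in\K^\Gamma$ with $\sup|t_\gamma|\le1$ whose
support belongs to $\F$. If the support of some $t\in\K^\Gamma$ is not in
$\F$, then by compactness of $\F$ it contains a finite set which is not in
$\F$. This set is also contained in the support of every point near $t$.
Hence $K$ is closed, and so it is compact in the product topology.

Define $e_\gamma\in C(K)$ by $e_\gamma(t)=t_\gamma$, and let $Y$ be the
closed linear span of these functions. For finitely supported
$(a_\gamma)$,
\begin{equation}
\Bigl\|\sum a_\gamma e_\gamma\Bigr\|_\infty
=\max_{B\in\F}\sum_{\gamma\in B}|a_\gamma| .
\end{equation}
A filling family contains all singletons, so $\|e_\gamma\|_\infty=1$. By
(5) the $e_\gamma$ have $\delta$--large averages in $Y$.

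Every sequence of distinct $e_\gamma$ is bounded and tends to zero
pointwise on $K$, and hence weakly. By the theorems of Eberlein--\v Smulian
and Krein, the closed absolutely convex hull $W$ of the $e_\gamma$ is
weakly compact. Form the reflexive space $Y_0$ and give it the equivalent
norm $\|y\|=\max\{|y|,\|y\|_\infty\}$. Then $\|e_\gamma\|=1$, and the
averages are still $\delta$--large.

A diagonal operator $e_\gamma\mapsto b_\gamma e_\gamma$ with
$\sup|b_\gamma|\le1$ maps $B_Y$ into $B_Y$, by (5), and $W$ into $W$. It
is therefore a contraction for $\|\cdot\|$. The closed linear span of the
$e_\gamma$ in $Y_0$ is the required space.
\end{proof}

Theorem A follows from 3.1 and 4.2. It has the following consequence for
the Banach--Saks property.

\begin{coro}
There is an uncountable weakly compact set in a Banach space in which no
sequence of distinct points has norm convergent arithmetic means.
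\end{coro}

\begin{proof}
Take $\{e_\alpha:\alpha<\omega_1\}\cup\{0\}$ in the space $Y$ above, built
from the family of 3.1. A sequence of distinct points of this set is
weakly null, so its means could only converge to $0$. But the $n$th mean
has norm at least $(1-\eps)(n-1)/n$.
\end{proof}

\note Theorem 4.2 has a converse, by a theorem of Elton [7] (Pajor [11]
for complex scalars). This states that for each $c>0$ there are
$\delta,c'>0$ with the following property: if $x_1,\ldots,x_n$ lie in the
unit ball of a Banach space and the mean of $\|\sum\pm x_i\|$ over all
signs is at least $cn$, then there is a set $B$ of at least $\delta n$
indices such that $\|\sum_{i\in B}a_ix_i\|\ge c'\sum_{i\in B}|a_i|$ for
all scalars. So, if $(x_\gamma)_{\gamma\in\Gamma}$ lies in the unit ball
and has $c$--large averages, the finite sets $B\subset\Gamma$ satisfying
this inequality form a $\delta$--filling family. It is compact if
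$(x_\gamma)$ contains no $\ell^1$--sequence. Thus $\Gamma$ carries a
compact filling family if and only if it indexes a bounded family with
large averages and without $\ell^1$--sequences.

\mysec{The $\ell^1$--theorem on $\omega_2$: preparations}

We use Chang's conjecture in its form as a partition relation.
\begin{quote}
(CC)\quad For every map $f$ from the finite subsets of $\omega_2$ to
$\omega_1$ there is an uncountable $Z\subset\omega_2$ such that $f$ takes
only countably many values on the finite subsets of $Z$.
\end{quote}
Silver showed that (CC) is consistent with ZFC if the existence of an
$\omega_1$--Erd\H os cardinal is; see [9].

\begin{defi}
Let $d=(d_1,\ldots,d_n)\in\N^n$ and
$P=\prod_{i=1}^n\{1,\ldots,d_i\}$. A {\em grid of shape $d$} is a family
of $n$--tuples
$$
(\alpha_1(p),\ldots,\alpha_n(p)),\qquad p\in P,
$$
of elements of $\omega_2$ such that $\alpha_i(p)=\alpha_j(q)$ if and only
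if $i=j$ and $p_m=q_m$ for all $m\ne i$. The map $p\mapsto\alpha_i(p)$ is
the $i$th {\em layer} of the grid. A set of $n$--tuples {\em contains} the
grid if it contains all of its tuples.
\end{defi}

One may think of $\alpha_i(p)$ as a name for the line through $p$ in the
$i$th direction of the box $P$. The ranges $A_1,\ldots,A_n$ of the layers
are pairwise disjoint, the $i$th layer takes each of its values exactly
$d_i$ times, and $|A_i|=|P|/d_i$.

\begin{theo}
Assume {\rm(CC)}. Let $\mathcal T$ be a countable collection such that
each $T\in\mathcal T$ is a set of $n(T)$--tuples of elements of
$\omega_2$, where $n(T)\in\N$. Suppose that every infinite sequence of
distinct elements of $\omega_2$ has an initial segment belonging to some
$T\in\mathcal T$. Then there is a $T\in\mathcal T$ which contains grids of
every shape $d\in\N^{n(T)}$.
\end{theo}

\begin{proof}
We shall construct sets $Z_j\subset W_j\subset\omega_2$ of cardinality
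$\aleph_1$, for $j\in\N$. Given these sets up to the index $j$, and given
$T\in\mathcal T$ with $n(T)\ge j$, let $T^{(j)}$ consist of those
$(\alpha_1,\ldots,\alpha_{n(T)})\in T$ which satisfy, for every $m\le j$,
$$
\alpha_m\in Z_m\qquad\mbox{and}\qquad
\alpha_i\notin W_m\ \mbox{ for all }i\ne m .
$$
In particular $T^{(0)}=T$. The construction will have two properties.
\begin{enumerate}
\item[(a)] If $m<j$, then $Z_j\cap W_m$ is empty and $W_j\cap W_m$ is
countable.
\item[(b)] Suppose that $n(T)\ge j$ and that $T^{(j)}$ contains a grid of
shape $d$, where $d_j=1$. Then, for every $r\in\N$, the set $T^{(j-1)}$
contains a grid of shape $(d_1,\ldots,d_{j-1},r,d_{j+1},\ldots,d_{n(T)})$.
\end{enumerate}

This will suffice. By (a) we can choose
$\alpha_i\in Z_i\setminus\bigcup_{m>i}W_m$ for every $i$, and then
$\alpha_i\notin W_m$ for all $m\ne i$. In particular the $\alpha_i$ are
distinct, so $(\alpha_1,\ldots,\alpha_n)\in T$ for some $T\in\mathcal T$
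and $n=n(T)$. This tuple is a grid of shape $(1,\ldots,1)$ in $T^{(n)}$.
Applying (b) for $j=n,n-1,\ldots,1$ we obtain a grid of any prescribed
shape in $T^{(0)}=T$.

It remains to define $Z_j$ and $W_j$ when the earlier sets are known.
Consider a triple $(T,d,R)$, where $T\in\mathcal T$, $n(T)\ge j$,
$d\in\N^{n(T)}$, $d_j=1$, and $R$ is a map from the corresponding box $P$
to $\omega_2$. Let $\mathcal G(T,d,R)$ be the set of all grids of shape
$d$ in $T^{(j-1)}$ whose $j$th layer is $R$. By the {\em rest} of such a
grid we mean the finite set $\bigcup_{i\ne j}A_i$. There are two cases.
\begin{enumerate}
\item[--] $\mathcal G(T,d,R)$ contains an infinite sequence of grids with
pairwise disjoint rests (repetitions are allowed if the rests are empty).
Then put $g(T,d,R)=\emptyset$.
\item[--] There is no such sequence. Choose grids from $\mathcal G(T,d,R)$
with pairwise disjoint rests for as long as this is possible, and let
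$g(T,d,R)$ be the union of their rests. This finite set meets the rest of
every member of $\mathcal G(T,d,R)$.
\end{enumerate}
For finite $s\subset\omega_2$ let $g(s)$ be the union of all $g(T,d,R)$
for which the range of $R$ lies in $s$. Only countably many triples are
involved, so $g(s)$ is countable.

Put $V=\bigcup_{m<j}W_m$, fix an injection $\iota:V\to\omega_1$, and
define
$$
f(s)=\sup\{\iota(\alpha):\alpha\in g(s)\cap V\}<\omega_1 .
$$
The set $\omega_2\setminus V$ has cardinality $\aleph_2$. By (CC) it
contains a set $Z_j$ of cardinality $\aleph_1$ such that $f$ is bounded,
on the finite subsets of $Z_j$, by a countable ordinal. Let
$$
W_j=Z_j\cup\bigcup\{g(s):s\subset Z_j\mbox{ finite}\}.
$$
Then $|W_j|=\aleph_1$ and $W_j\cap V$ is countable, so (a) holds.

To verify (b), take a grid of shape $d$ in $T^{(j)}$ with $d_j=1$, and let
$R$ be its $j$th layer. The grid belongs to $\mathcal G(T,d,R)$. The range
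of $R$ lies in $Z_j$, so $g(T,d,R)\subset W_j$. The rest of the grid is
disjoint from $W_j$, and this excludes the second case. Hence
$\mathcal G(T,d,R)$ contains $r$ grids with pairwise disjoint rests. They
have the same $j$th layer, and the range of this layer meets none of the
rests. Using them as the slices $p_j=1,\ldots,p_j=r$ of a larger box, we
obtain the grid required in (b).
\end{proof}

\mysec{The $\ell^1$--theorem on $\omega_2$}

Theorem B is the case of the next result in which $\Theta$ consists of all
scalars of modulus one.

\begin{theo}
Assume {\rm(CC)}. Let $c>0$, let $\Theta$ be a nonempty set of scalars of
modulus one, and let $(x_\alpha)_{\alpha<\omega_2}$ be a family in a
Banach space such that
\begin{equation}
\Bigl\|\sum_{\alpha\in A}\theta_\alpha x_\alpha\Bigr\|\ge c|A|
\qquad(A\subset\omega_2\mbox{ finite},\ \theta_\alpha\in\Theta).
\end{equation}
Then there are distinct $\alpha_1,\alpha_2,\ldots$ in $\omega_2$ such that
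$$
\Bigl\|\sum_{i=1}^nt_i\theta_ix_{\alpha_i}\Bigr\|\ge c\sum_{i=1}^nt_i
\qquad(n\in\N,\ t_i\ge0,\ \theta_i\in\Theta).
$$
\end{theo}

\begin{proof}
Let $\Theta_0$ be a countable dense subset of $\Theta$. For $n\in\N$,
$d\in\N^n$ and $\theta\in\Theta_0^n$ put
$$
T(d,\theta)=\Bigl\{(\alpha_1,\ldots,\alpha_n):
\Bigl\|\sum_{i=1}^n\frac{\theta_i}{d_i}x_{\alpha_i}\Bigr\|
<c\sum_{i=1}^n\frac1{d_i}\Bigr\}.
$$
Suppose that the conclusion fails. For every sequence of distinct indices
we then have $\|\sum_{i\le n}t_i\theta_ix_{\alpha_i}\|<c\sum_{i\le n}t_i$
for suitable $n$, $t_i$ and $\theta_i$. The inequality is strict, so we
may assume that the $t_i$ are positive rationals and that
$\theta_i\in\Theta_0$. By homogeneity we may take the $t_i$ to be positive
integers, and after division by their product they have the form $1/d_i$.
Thus the sets $T(d,\theta)$ satisfy the hypothesis of 5.2.

It follows that some $T(d,\theta)$ contains grids of every shape, and in
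particular a grid whose shape is this same $d$. Let $A_1,\ldots,A_n$ be
the ranges of its layers and $A$ their union. Every point of $A_i$ is
taken $d_i$ times by the $i$th layer, and therefore
$$
\Bigl\|\sum_{i=1}^n\theta_i\sum_{\alpha\in A_i}x_\alpha\Bigr\|
=\Bigl\|\sum_{p\in P}\sum_{i=1}^n\frac{\theta_i}{d_i}x_{\alpha_i(p)}\Bigr\|
<c\,|P|\sum_{i=1}^n\frac1{d_i}=c\sum_{i=1}^n|A_i|=c|A| .
$$
This contradicts (6).
\end{proof}

\begin{coro}
Under {\rm(CC)} there is no compact $\delta$--filling family on
$\omega_2$, for any $\delta>0$.
\end{coro}

\begin{proof}
Otherwise 4.2 would give a normalized family
$(e_\alpha)_{\alpha<\omega_2}$ with $\delta$--large averages in a
reflexive space. By 6.1 this space would contain $\ell^1$, which is
impossible.
\end{proof}

\begin{coro}
If {\rm(CC)} is consistent with {\rm ZFC}, then the existence of a compact
$1/2$--filling family on $\R$ is independent of {\rm ZFC}.
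\end{coro}

\begin{proof}
Under the continuum hypothesis such a family exists by 3.1. For the other
direction, add $\aleph_2$ Cohen reals to a model of (CC). It is well known
that (CC) is preserved. Indeed, by the countable chain condition cardinals
are preserved and every $f$ as in (CC) is dominated by a map $f_0$ of the
same kind from the ground model; a set $Z$ which works for $f_0$ also
works for $f$. In the extension $\R$ has a subset of cardinality
$\aleph_2$. A compact filling family on $\R$ would restrict to one on this
subset, contrary to 6.2.
\end{proof}

\note We do not know whether a compact filling family on $\omega_2$ can
exist in some other model of ZFC, for instance under $V=L$.

\bigskip
\begin{center}
{\sc References}
\end{center}
\begingroup
\renewcommand{\labelenumi}{[\arabic{enumi}]}
\begin{enumerate}
\item Apter, A.W. and D\v zamonja, M.: Some remarks on a question of
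D.~H.~Fremlin regarding $\eps$--density\\
Arch. Math. Logic 40, 2001, 531--540.
\item Avil\'es, A., Plebanek, G. and Rodr\'{\i}guez, J.: The McShane
integral in weakly compactly generated spaces\\
J. Funct. Anal. 259, 2010, 2776--2792.
\item Behrends, E.: New proofs of Rosenthal's $\ell^1$--theorem and the
Josefson--Nissenzweig theorem\\
Bull. Polish Acad. Sci. Math. 43, 1995, 283--295.
\item Davis, W.J., Figiel, T., Johnson, W.B. and Pe{\l}czy\'nski, A.:
Factoring weakly compact operators\\
J. Funct. Anal. 17, 1974, 311--327.
\item Dodos, P. and Kanellopoulos, V.: On filling families of finite
subsets of the Cantor set\\
Math. Proc. Cambridge Philos. Soc. 145, 2008, 165--175.
\item D\v zamonja, M. and Plebanek, G.: Precalibre pairs of measure
algebras\\
Topology Appl. 144, 2004, 67--94.
\item Elton, J.: Sign-embeddings of $\ell_1^n$\\
Trans. Amer. Math. Soc. 279, 1983, 113--124.
\item Fremlin, D.H.: Problem DU\\
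Problem list and accompanying note, University of Essex.
\item Kanamori, A.: The Higher Infinite\\
Second edition, Springer--Verlag, Berlin, 2003.
\item L\'opez-Abad, J. and Todorcevic, S.: Positional graphs and
conditional structure of weakly null sequences\\
Adv. Math. 242, 2013, 163--186.
\item Pajor, A.: Plongement de $\ell_1^n$ dans les espaces de Banach
complexes\\
C. R. Acad. Sci. Paris S\'er. I 296, 1983, 741--743.
\item Rosenthal, H.P.: A characterization of Banach spaces containing
$\ell^1$\\
Proc. Nat. Acad. Sci. USA 71, 1974, 2411--2413.
\item Schreier, J.: Ein Gegenbeispiel zur Theorie der schwachen
Konvergenz\\
Studia Math. 2, 1930, 58--62.
\item Todorcevic, S.: Partitioning pairs of countable ordinals\\
Acta Math. 159, 1987, 261--294.
\end{enumerate}
\endgroup

\end{document}
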